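# Vizing's average degree conjecture holds up to an additive constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vizing conjectured in 1968 that every edge-chromatic critical graph with maximum degree $\Delta$ and $n$ vertices has average degree at least $\Delta-1+3/n$. The best general lower bound was $(1-o(1))\Delta$, due to Cao and Chen. We prove the bound $\Delta-10^4$. Consequently, a graph is $\Delta$-edge-colorable whenever its maximum degree $\Delta$ exceeds its maximum average degree by at least $10^4$.

## 1. Introduction

All graphs are finite and simple. By Vizing's theorem, a graph of maximum degree $\Delta$ has chromatic index $\Delta$ (*class 1*) or $\Delta+1$ (*class 2*). A class 2 graph of maximum degree $\Delta$ is *$\Delta$-critical* if all its proper subgraphs are $\Delta$-edge-colorable. Every class 2 graph of maximum degree $\Delta$ contains a $\Delta$-critical subgraph.

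Many theorems say that sparse graphs of large maximum degree are class 1. For example, $K_5$-minor-free graphs have average degree less than 6, and Feng, Gao and Wu [6] showed that they are class 1 when $\Delta\ge7$. The general principle behind such results is the following conjecture.

**Conjecture** (Vizing [11]). Every $\Delta$-critical graph $G$ on $n$ vertices has average degree $\bar d(G)\ge\Delta-1+3/n$.

The main general lower bounds on $\bar d(G)$ have been:

| Bound | Source |
|---|---|
| $(\Delta+\sqrt{2\Delta-1})/2$ | Sanders and Zhao [8] |
| $2(\Delta+1)/3$ | Woodall [12] |
| $3\Delta/4-8$ | Cao and Chen [1] |
| $(1-\varepsilon)\Delta$ for $\Delta\ge\Delta_0(\varepsilon)$ | Cao and Chen [2], as stated in [4] |

The conjecture itself is known for $\Delta\le6$ (see [7]). Chen, Folz and Shan [4] recently proved it for large dense graphs, namely when $n$ is large and $\Delta\ge2\lfloor(n-1)/8\rfloor$.

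We replace the error term $o(\Delta)$ by an absolute constant, with no assumption on the order or the minimum degree.

**Theorem 1.** Every $\Delta$-critical graph $G$ satisfies $\bar d(G)>\Delta-10^4$.

This is best possible apart from the value of the constant. Indeed, for even $\Delta$, deleting $\Delta/2-1$ edges from $K_{\Delta+1}$ leaves too many edges for $\Delta$ matchings. A $\Delta$-critical subgraph of this graph is spanning and has average degree at most $\Delta-1+3/(\Delta+1)$. We have not optimized the constant, and we do not prove the exact conjecture.

**Corollary 2.**

(a) If every subgraph of $G$ has average degree at most $\Delta(G)-10^4$, then $G$ is class 1.

(b) Every independent set in a $\Delta$-critical graph on $n$ vertices has fewer than $(1/2+5000/\Delta)n$ vertices.

*Proof.* For (a), if $G$ were class 2, a $\Delta(G)$-critical subgraph would contradict Theorem 1. For (b), every edge has an end outside the independent set $I$, so $(\Delta-10^4)n/2<|E(G)|\le\Delta(n-|I|)$. ∎

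Part (a) gives an analogue of the theorem of [6] for every proper minor-closed class: if its members have average degree at most $m$, then those with $\Delta\ge m+10^4$ are class 1. It also proves Goldberg's density conjecture (see [5]) for simple graphs up to an additive constant. Part (b) proves Vizing's independence number conjecture, which predicts the bound $n/2$, up to a factor $1+O(1/\Delta)$.

**Method.** An edge leading to a vertex that misses many colors can play the role of a missing color. This idea appears in earlier work (see [1, 3]). We combine it with two counting arguments.

- In Section 3 we recolor many short paths with the same color pattern simultaneously. This shows that, for each pattern, only a bounded number of paths in the whole graph resist recoloring. Recolorings on disjoint sets of colors can then be combined. This handles vertices of degree greater than $\Delta/10$.
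- In Sections 4 and 5 we handle the remaining vertices. We find a forbidden colored configuration and apply a switching argument to a uniformly random coloring.

## 2. Preliminaries

From now on $G$ is $\Delta$-critical with $n$ vertices. We assume $\Delta>10^4$, since otherwise Theorem 1 is trivial. Write $s(v)=\Delta-d(v)$. We must show that $\sum_v s(v)<10^4n$. The only external result we need is the following.

**Vizing's Adjacency Lemma** [10]. If $uv\in E(G)$, then $v$ has at least $\Delta-d(u)+1$ neighbors of degree $\Delta$ other than $u$.

A *$P$-coloring* is a proper edge coloring with colors from the set $P$. Unless stated otherwise, $P=\{1,\dots,\Delta\}$. A vertex *misses* a color if no incident edge has that color.

An *$(a,b)$-chain* is a component of the spanning subgraph formed by the edges colored $a$ or $b$. It is an even cycle or a path, possibly a single vertex. *Swapping* a chain exchanges its two colors. A vertex $u$ that misses $a$ or $b$ is an end of its chain, which we call the *$(a,b)$-path from $u$*.

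Suppose that every vertex of a set $U$ misses $a$. The operation
$$[a\to b]\ \text{ on }U$$
swaps, once each, all $(a,b)$-paths having an end in $U$. Afterwards every vertex of $U$ misses $b$. A vertex missing both colors is unaffected.

Distinct vertices $p,q$ of a graph $J$ are *$P$-locked* if no $P$-coloring of $J$ has a color missing at both. For example, if $H$ has no $P$-coloring and $pq\in E(H)$, then $p,q$ are $P$-locked in $H-pq$. We use the following standard fact.

**(L)** If $p,q$ are $P$-locked, and in some $P$-coloring $p$ misses $a$ and $q$ misses $b$, then $p$ and $q$ are the two ends of an $(a,b)$-path.

Indeed, otherwise swapping the $(a,b)$-path from $q$ makes both vertices miss $a$.

## 3. A bound on $\sum d(v)s(v)$

Define
$$t(v)=\sum_{u\in N(v)}s(u),\qquad T(w)=\sum_{v\in N(w)}t(v),$$
$$V_1=\{v:t(v)\le200\Delta\},\qquad V_2=\{w:T(w)\le200\Delta^2\}.$$

**Proposition 3.** If $xy\in E(G)$ and $s(x)\ge2$, then
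$$|N(x)\cap V_1|+|N(y)\cap V_2|\ge\Delta/2.$$

Fix such an edge and a coloring $\varphi$ of $G-xy$. Fix three colors $a_1,a_2,a_3$ missing at $x$ and a color $\alpha$ missing at $y$. These four colors are distinct, because $x$ and $y$ are locked.

A chain is *safe* if it contains neither $x$ nor $y$. For a set $Q$ of colors, a *safe $Q$-recoloring* is a sequence of swaps of safe chains, each using two colors of $Q$. It changes no edge at $x$ or $y$. Its availability and its effect depend only on the color classes of the colors in $Q$.

For any two colors, at most two chains are unsafe, and together they have at most four ends. So $[a\to b]$ can be performed safely on $U$ after discarding at most four vertices of $U$.

**Lemma 4.** The following hold for $\varphi$.

(i) Let $a,c,\delta$ be distinct colors. Consider the ordered edges $vu$ with $\varphi(vu)=c$ and $\delta$ missing at $u$. For all but at most 8 of them, some safe $\{a,c,\delta\}$-recoloring gives $vu$ the color $a$.

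(ii) Let $c,c',\delta$ be distinct colors outside $\{a_1,a_2\}$. Consider the paths $wvu$ with $\varphi(wv)=c'$, $\varphi(vu)=c$ and $\delta$ missing at $u$. For all but at most 20 of them, some safe $\{a_1,a_2,c,c',\delta\}$-recoloring gives $wv$ the color $a_1$ or $a_2$.

*Proof.* In each part, the edge or path is determined by its last vertex $u$. Let $U$ be the set of last vertices of those for which no suitable recoloring exists. We perform each operation below safely on $U$, discarding at most four vertices each time.

(i) Suppose $|U|\ge9$. Perform $[\delta\to a]$ and then $[a\to c]$. Some vertex $u$ survives, and its edge $vu$ now has color $a$. This contradicts the definition of $U$.

(ii) Suppose $|U|\ge21$. Perform $[\delta\to a_1]$, $[a_1\to c]$ and $[c\to a_2]$. At least nine paths survive. In each of them, $wv$ has color $c'$, $vu$ has color $a_1$, and $u$ misses $a_2$.

If one of these edges $wv$ lies on a safe $(a_2,c')$-chain, swapping that chain gives a contradiction. So all of them lie on unsafe chains, and the safe operation $[a_2\to c']$ leaves them colored $c'$. Perform it, and then perform $[c'\to a_1]$. Some vertex $u$ survives. The last path swapped from $u$ begins with $uvw$, so $wv$ now has color $a_1$, a contradiction. ∎

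The next definitions always refer to the original coloring $\varphi$.

- A *pair at $v$* is a pair $(u,\delta)$ with $vu\in E(G-xy)$ and $\delta$ missing at $u$.
- It is an *$a$-link* if $a,\varphi(vu),\delta$ are distinct and the recoloring of Lemma 4(i) exists.
- The vertex $v$ is *$a$-open* if there are more than $35\Delta$ $a$-links at $v$.

Let $\tau(v)$ be the number of pairs at $v$. Then $\tau(v)\ge t(v)$ for $v\notin\{x,y\}$. At most $\Delta$ pairs at $v$ have a given value of $\delta$, and at most $\Delta$ have a given value of $\varphi(vu)$. In particular, at most $2\Delta$ pairs at $v$ have $a\in\{\varphi(vu),\delta\}$. By Lemma 4(i), at most $8\Delta^2$ other pairs in the whole graph fail to be $a$-links. So for every set $S$ of at most $\Delta$ vertices, none of them $a$-open,
$$\sum_{v\in S}\tau(v)\le(35+2+8)\Delta^2=45\Delta^2.\tag{1}$$

**Lemma 5.** Let $Z$ be a set of at most 14 colors, let $a,b\in Z$ be distinct, and let $v$ be $a$-open. Let $\psi$ be a coloring of $G-xy$ in which $a$ and all colors outside $Z$ have the same color classes as in $\varphi$. Then $\psi$ has a safe recoloring, using only $a$, $b$ and three colors outside $Z$, such that:

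- the edge of color $b$ at $v$, if there is one, keeps its color;
- afterwards some edge $vu$ has color $a$, where $u$ misses $b$ and $u,v\notin\{x,y\}$.

*Proof.* Discard the $a$-links $(u,\delta)$ at $v$ with $\delta\in Z$ or $\varphi(vu)\in Z$. There are at most $28\Delta$ of these. For each $\delta\notin Z$, at most three $(\delta,b)$-chains of $\psi$ meet $\{x,y,v\}$, and they have at most six ends. Discard the links $(u,\delta)$ for which $u$ is such an end. There are at most $6\Delta$ of these.

More than $\Delta$ links remain, so two of them, $(u,\delta)$ and $(u,\delta')$, have the same vertex $u$. Swap the $(\delta',b)$-path from $u$, which avoids $x,y,v$. Now $u$ misses $b$. The classes of $a$, $\varphi(vu)$ and $\delta$ are still those of $\varphi$, so we can perform the recoloring belonging to the link $(u,\delta)$. It gives $vu$ the color $a$ and does not involve $b$. Since a safe recoloring has changed the color of $vu$, we have $u,v\notin\{x,y\}$. ∎

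*Proof of Proposition 3.* For a color $g\notin\{\alpha,a_1,a_2,a_3\}$, put $R_g=\{\alpha,a_1,a_2,a_3,g\}$.

Call $g$ *$x$-good* if $x$ misses $g$, or the edge $xz$ of color $g$ leads to an $a_3$-open vertex $z$.

Call $g$ *$y$-good* if $y$ misses $g$, or, for the edge $yw$ of color $g$, there are a path $wvu$ and a color $\delta$ missing at $u$ such that:

- $v$ is both $\alpha$-open and $g$-open;
- $\varphi(wv),\varphi(vu),\delta$ are distinct and lie outside $R_g$;
- the recoloring of Lemma 4(ii) exists for $wvu$ and $\delta$.

**No color is both $x$-good and $y$-good.** Suppose $g$ is both. We make first $y$ and then $x$ miss $g$. Throughout, $Z$ consists of $R_g$ and all colors used in swaps so far. If $y$ already misses $g$, skip Steps 1–3.

1. Use the recoloring of Lemma 4(ii) to give $wv$ a color $b\in\{a_1,a_2\}$. Now $|Z|\le8$, and the classes of $\alpha,g,a_3$ are unchanged.

2. Apply Lemma 5 at $v$ with the ordered pair of colors $(\alpha,b)$. We obtain an edge $vu'$ of color $\alpha$, where $u'\notin\{x,y\}$ misses $b$. By (L), $x$ and $y$ are the ends of an $(\alpha,b)$-path, so the $(\alpha,b)$-path from $u'$ is safe. It begins with $u'vw$. Swap it, giving $wv$ the color $\alpha$. Now $|Z|\le11$, and the classes of $g,a_3$ are unchanged.

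3. Apply Lemma 5 at $v$ with $(g,\alpha)$. We obtain a path $ywvu''$ colored $g,\alpha,g$, both of whose ends miss $\alpha$. It is an entire chain and it avoids $x$. Swap it, so that $y$ misses $g$. Now $|Z|\le14$, and the class of $a_3$ is unchanged.

4. No edge at $x$ has changed color. If $x$ does not miss $g$, apply Lemma 5 at $z$ with $(a_3,g)$. We obtain a path $xzu'''$ colored $g,a_3$, where $x$ misses $a_3$ and $u'''$ misses $g$. It is an entire chain and it avoids $y$. Swap it.

Now both $x$ and $y$ miss $g$, a contradiction.

**Colors that are not $x$-good.** These colors correspond to distinct neighbors $z\ne y$ of $x$ that are not $a_3$-open. By (1), at most $45\Delta/200$ of these neighbors lie outside $V_1$.

**Colors that are not $y$-good.** Let $g$ be such a color, let $\varphi(yw)=g$, and suppose $w\notin V_2$. Consider the triples $(v,u,\delta)$ where $v\in N(w)\setminus\{x,y\}$ and $(u,\delta)$ is a pair at $v$. Since $t(x),t(y)\le\Delta^2$, there are more than $198\Delta^2$ triples. Among them:

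- at most $90\Delta^2$ have $v$ not $\alpha$-open or not $g$-open, by (1);
- at most $5\Delta^2$ have $\varphi(wv)\in R_g$;
- at most $12\Delta^2$ have $\varphi(vu)$ or $\delta$ in $R_g\cup\{\varphi(wv)\}$.

More than $91\Delta^2$ triples remain. Since $g$ is not $y$-good, each gives a path $wvu$ and a color $\delta$ forming an exception in Lemma 4(ii). There are at most $20\Delta^3$ such exceptions in the whole graph, and different colors $g$ give different vertices $w$. So at most $20\Delta/91$ colors that are not $y$-good have $w\notin V_2$.

Altogether,
$$\Delta-4\le|N(x)\cap V_1|+|N(y)\cap V_2|+\frac{45}{200}\Delta+\frac{20}{91}\Delta,$$
which implies the proposition. ∎

**Corollary 6.** $\sum_v d(v)s(v)\le801\Delta n$.

*Proof.* Multiply the inequality of Proposition 3 by $s(x)$ and sum over all ordered edges $xy$ with $s(x)\ge2$. This gives
$$\frac\Delta2\sum_{x:\,s(x)\ge2}d(x)s(x)\le\Delta\sum_{v\in V_1}t(v)+\sum_{w\in V_2}T(w)\le400\Delta^2n.$$
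The vertices with $s(v)=1$ contribute at most $\Delta n$ to $\sum_v d(v)s(v)$. ∎

## 4. A forbidden fork

Call a vertex of $G$ *small* if its degree is at most $\Delta/10$. It remains to show that there are $O(n/\Delta)$ small vertices.

The next lemma is essentially a special case of the Kostochka–Stiebitz lemma on short Kierstead paths (see [9]). We include a proof.

**Lemma 7.** Let $p,q$ be $P$-locked in a graph $J$, with $d_J(q)=1$. Suppose $J$ has a $P$-coloring in which $p$ misses a color. Then $J$ has no path $pvu$ with $u\ne q$ and $d_J(u)\le|P|-2$.

*Proof.* Suppose there is such a path. Let $c$ be the color of the edge at $q$. Since $q$ misses all other colors, $p$ misses $c$. By (L), $p$ and $q$ are the ends of a $(c,\delta)$-path for every $\delta\ne c$. So every $(c,\delta)$-path from $u$ avoids $p$ and $q$, and this remains true after swapping such paths.

Let $a$ be the color of $pv$. We operate on $\{u\}$. If $u$ does not miss $c$, perform $[\delta\to c]$ for some $\delta$ missing at $u$. Next perform $[c\to a]$. If $u$ now does not miss $c$, perform $[\delta'\to c]$ for some $\delta'\ne a$ missing at $u$. Now $u$ misses both $a$ and $c$.

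Finally perform $[c\to b]$, where $b$ is the current color of $vu$. Then $pvu$ is an entire $(a,c)$-chain, contradicting (L). ∎

**Lemma 8.** Let $xy\in E(G)$ with $x$ small. Let $\varphi$ be a coloring of $G-xy$, and let $A$ be the set of colors missing at $x$. There are no distinct vertices $w,v_1,v_2,u_1,u_2\notin\{x,y\}$ such that:

- $u_1$ and $u_2$ are small;
- $yw,\ wv_1,\ v_1u_1,\ wv_2,\ v_2u_2$ are edges with colors in $A$;
- $\varphi(v_2u_2)$ is missing at $u_1$ and differs from $\varphi(yw)$ and $\varphi(wv_1)$.

*Proof.* Suppose there are such vertices. Let $\alpha$ be missing at $y$, let $\beta=\varphi(yw)$, and put $P=A\cup\{\alpha\}$. Let $H$ be the spanning subgraph consisting of $xy$ and the edges with colors in $P$. Then $H$ has no $P$-coloring, since one would extend to a coloring of $G$. From now on we work in $H$ with colors from $P$.

The only colored edge at $x$ has color $\alpha$. By (L), the following holds as long as the edges at $x$ and $y$ keep their colors.

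**(†)** For every $\delta\in A$, an $(\alpha,\delta)$-path from $u_1$ or $u_2$ avoids $x$ and $y$. If $\delta=\beta$, it also avoids $w$.

Every swap in Stages 1 and 2 is of this kind, so (†) holds throughout those stages.

At least $0.7\Delta$ colors of $A$ are missing at both $u_1$ and $u_2$. Reserve seven of them that do not appear on the five given edges, and call them *spare*. To *clear $\alpha$* on a set $U\subseteq\{u_1,u_2\}$ means to perform $[\sigma\to\alpha]$ on $U$, where $\sigma$ is a spare color not used before.

**Stage 1: a procedure.** Let $u_i\in U\subseteq\{u_1,u_2\}$, and suppose $wv_i$ still has its original color $a$. Note that $a\notin\{\alpha,\beta\}$. Perform the following on $U$.

1. Clear $\alpha$, perform $[\alpha\to\beta]$, and clear $\alpha$ again. Now all of $U$ misses $\alpha$ and $\beta$. Let $b$ be the current color of $v_iu_i$, so $b\notin\{\alpha,\beta,a\}$.
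2. Perform $[\alpha\to a]$. Now all of $U$ misses $a$ and $\beta$.
3. There are two cases.
   - If $wv_i$ still has color $a$, clear $\alpha$.
   - Otherwise $wv_i$ has color $\alpha$. Perform $[\beta\to\alpha]$, which changes no edge at $w$ by (†). Then perform $[\alpha\to b]$. The path from $u_i$ begins with $u_iv_iw$, so $wv_i$ gets color $b$. Finally clear $\alpha$, which gives $v_iu_i$ a spare color.

In both cases, all of $U$ ends up missing $\alpha$ and the color of $wv_i$, which is $a$ or $b$. Only $\alpha,\beta,a,b$ and three spare colors are involved.

**Stage 2: preparing the fork.** Run the procedure with $i=2$ and $U=\{u_1,u_2\}$. Here $b=\varphi(v_2u_2)$, which is missing at $u_1$. The color of $wv_1$ is not involved.

Let $c_1,c_2$ be the resulting colors of $wv_2,v_2u_2$. They differ from $\alpha$, $\beta$ and $\varphi(wv_1)$, and $u_1$ misses $c_1$. We check that $u_1$ also misses $c_2$. In the first case of Step 3, $c_2=b$ and no swap involved $b$. In the second case, $u_1$ misses both colors of each of the last two operations. So it is unaffected by them and still misses the spare color $c_2$.

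Next run the procedure with $i=1$ and $U=\{u_1\}$, and let $\gamma$ be the resulting color of $wv_1$. On $\{u_1\}$, perform $[\alpha\to\beta]$ and clear $\alpha$, so that $u_1$ misses $\alpha,\beta,\gamma$. Then perform $[\alpha\to h]$, where $h$ is the current color of $v_1u_1$, and finally $[\beta\to\alpha]$. None of the operations in this paragraph involves $c_1$ or $c_2$, because these colors stay missing at $u_1$ and so never appear on $v_1u_1$.

Now the colors $\alpha,\beta,\gamma,c_1,c_2$ are distinct, and:

- the path $ywv_1u_1$ is colored $\beta,\gamma,\beta$;
- the path $wv_2u_2$ is colored $c_1,c_2$;
- $u_1$ misses $\alpha,\gamma,c_1,c_2$.

**Stage 3: the contradiction.** We first observe:

**(‡)** There is no $P$-coloring of $H-yw$ in which $xy$ and $wv_1$ have color $\beta$, both $x$ and $y$ miss $\alpha$, $u_1$ misses $\beta$, and $w$ misses the color of $v_1u_1$.

Given such a coloring, we could recolor $xy$ with $\alpha$, exchange the colors of $wv_1$ and $v_1u_1$, and color $yw$ with $\beta$. This would be a $P$-coloring of $H$.

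In the coloring from Stage 2, uncolor $yw$, color $xy$ with $\beta$, and exchange the colors of $wv_1$ and $v_1u_1$. This is a $P$-coloring of $H-yw$ in which $y$ misses $\alpha$ and $w$ misses $\gamma$. By (L), the $(\alpha,\gamma)$-path from $x$ avoids $y$ and $w$. Swap it, so that $x$ misses $\alpha$. By (‡), this swap must have changed $v_1u_1$ from $\gamma$ to $\alpha$. So $u_1$ now misses $\beta,\gamma,c_1,c_2$.

Let $P'$ be the set of colors of $P\setminus\{\beta\}$ now missing at $u_1$. Then $\alpha\notin P'$ and $|P'|\ge0.8\Delta-1$. Let $J$ be the spanning subgraph formed by the edges with colors in $P'$. In $J$, the vertex $u_1$ is isolated, $x$ has degree one, and $w$ misses $\gamma\in P'$. Moreover, $J$ contains the path $wv_2u_2$, and $d_J(u_2)\le|P'|-2$. By Lemma 7, $w$ and $x$ are not $P'$-locked in $J$.

So we can recolor $J$ with colors from $P'$ so that $w$ and $x$ both miss some $\kappa\in P'$. By (L), $y$ and $w$ are then the ends of an $(\alpha,\kappa)$-path in $H-yw$, while $x$ misses both $\alpha$ and $\kappa$. Hence the $(\alpha,\kappa)$-path from $u_1$ avoids $x,y,w$. Swapping it gives $v_1u_1$ the color $\kappa$, contradicting (‡). ∎

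## 5. There are few small vertices

Let $X$ be the set of small vertices. By the Adjacency Lemma, $d(u)+d(v)\ge\Delta+2$ for every edge $uv$. So all degrees are at least 2, and $X$ is independent. Also, a vertex with a small neighbor $u$ has at most $d(u)-1$ small neighbors. Taking $u$ of least degree, we get
$$\sum_{u\in N(v)\cap X}\frac1{d(u)}\le1\qquad\text{for every vertex }v.\tag{2}$$

For an integer $k$, define
$$L_k(w)=\sum_{v\in N(w)}\ \sum_{\substack{u\in N(v)\cap X\\ d(u)\ge k}}\frac1{d(u)}.$$
The terms with a given $v$ sum to at most 1 by (2). The terms with a given $u$ also sum to at most 1, since there are at most $d(u)$ of them.

**Proposition 9.** Let $x\in X$, $k=d(x)$ and $y\in N(x)$. At least $0.4\Delta$ neighbors $w$ of $y$ satisfy $L_k(w)\le63$.

*Proof.* Let $W=\{w\in N(y)\setminus\{x\}:L_k(w)>63\}$. Since $d(y)-1\ge0.9\Delta$, it suffices to show that $|W|\le\Delta/2$.

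A *branch* at $w\in W$ is a path $wvu$ avoiding $x$ and $y$, with $u\in X$ and $d(u)\ge k$. As $X$ is independent, a term of $L_k(w)$ that does not come from a branch has $v=y$, $u=x$ or $u=w$. These terms sum to at most 3. So we can give each branch $B=wvu$ a weight
$$0\le\omega(B)\le\frac1{d(u)}\le\frac1k$$
such that the branches at each $w\in W$ have total weight exactly 60.

Let $D$ be the set of $k-1$ colors present at $x$ in some coloring of $G-xy$, and let $A$ be the set of remaining colors. Let $\Omega$ be the set of all colorings of $G-xy$ in which $x$ misses exactly $A$. A branch is *clean* in $\varphi\in\Omega$ if both its edges have colors in $A$.

**Claim 1.** In every $\varphi\in\Omega$, the clean branches have total weight at most $8|W|+6\Delta$.

At most $\Delta/10$ vertices $w\in W$ have $\varphi(yw)\in D$, and they contribute at most $6\Delta$. So suppose, for a contradiction, that $\varphi(yw)\in A$ and the clean branches at $w$ have weight greater than 8.

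Choose a clean branch $wv_1u_1$ with $d(u_1)$ least. Let $S$ consist of $\varphi(yw)$, $\varphi(wv_1)$ and the colors present at $u_1$. Then $|S|\le d(u_1)+2\le2d(u_1)$.

Since $X$ is independent, a branch $wvu$ meeting $\{v_1,u_1\}$ has $v=v_1$ or $u=u_1$. These branches have total weight at most 2. Hence more than $6d(u_1)$ clean branches at $w$ avoid $v_1$ and $u_1$. By Lemma 8, their last edges all have colors in $S$. So four of them have the same last color $c\in A$, and their four last vertices are distinct.

Choose $\delta\in A\setminus S$ missing at all four vertices. This is possible because at most $0.6\Delta+2$ of the $\Delta$ colors are excluded. Each of the four vertices is an end of a $(c,\delta)$-path, and so is $u_1$. Thus the $(c,\delta)$-chain through $u_1$ contains at most one of the four, and the chain through $w$ contains at most two. So the path from one of the four avoids both $u_1$ and $w$. Swapping it changes no edge at $x$, $w$ or $u_1$, and gives the corresponding branch the last color $\delta\in A\setminus S$. This contradicts Lemma 8 and proves Claim 1.

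**Claim 2.** For uniformly random $\varphi\in\Omega$, the expected total weight of the clean branches is at least $30|W|-4\Delta$.

For $(c,\delta)\in D\times A$, let $Q_{c,\delta}$ be the $(c,\delta)$-path from $x$ in $\varphi$, directed away from $x$. Swapping any other $(c,\delta)$-chain gives a coloring in $\Omega$.

Fix a branch $B=wvu$. If it is not clean, one of the following events occurs:

- $E_1$: $\varphi(vu)\in D$;
- $E_2$: $\varphi(vu)\in A$, and $\varphi(wv)$ is in $D$ and missing at $u$;
- $E_3$: $\varphi(wv)$ is in $D$ and present at $u$.

Let $e_1(B),e_2(B),e_3(B)$ be the expected numbers of pairs $(c,\delta)\in D\times A$ such that, respectively:

- the last two vertices of $Q_{c,\delta}$ are $v,u$, in this order;
- the last three vertices of $Q_{c,\delta}$ are $w,v,u$, in this order;
- the last vertex of $Q_{c,\delta}$ is $u$, and $c=\varphi(wv)$.

In every coloring in $\Omega$, the vertex $u$ misses at least $0.8\Delta$ colors of $A$.

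For $\varphi\in E_1$, put $c=\varphi(vu)$ and choose any $\delta\in A$ missing at $u$. Swap the $(c,\delta)$-path from $u$, unless it ends at $x$. A given result $\psi\in\Omega$ arises from at most $|D|$ pairs $(\varphi,\delta)$, because $\delta=\psi(vu)$ and the choice of $c\in D$ then determines $\varphi$. Hence
$$0.8\Delta\Pr(E_1)\le0.1\Delta+e_1(B).$$

For $\varphi\in E_2$, the $(\varphi(wv),\varphi(vu))$-path from $u$ begins with $uvw$. Unless it ends at $x$, swapping it gives a coloring in $E_1$, and this map is injective. Hence
$$\Pr(E_2)\le\Pr(E_1)+e_2(B).$$

For $\varphi\in E_3$, put $c=\varphi(wv)$ and choose any $\delta\in A$ missing at $u$. Swap the $(c,\delta)$-path from $u$, unless it ends at $x$. In the result $\psi$, either $\psi(wv)=\delta$ and $c\in D$, or $\psi(wv)=c$ and $\delta$ is present at $u$. So a given $\psi$ arises from at most $|D|+d(u)\le0.2\Delta$ pairs $(\varphi,\delta)$. Hence
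$$0.8\Delta\Pr(E_3)\le0.2\Delta+e_3(B).$$

Combining the three estimates gives
$$\Pr(B\text{ is not clean})\le\frac12+\frac{5e_1(B)}{2\Delta}+e_2(B)+\frac{5e_3(B)}{4\Delta}.\tag{3}$$

Now fix $\varphi$ and one of the at most $k\Delta$ pairs $(c,\delta)$. It is counted in $e_1$ for at most $\Delta$ branches, of total weight at most $\Delta/k$. It is counted in $e_2$ for at most one branch, of weight at most $1/k$. For $e_3$, the vertex $u$ is determined, and each $v\in N(u)$ determines at most one $w$, so the total weight is at most 1. Therefore
$$\sum_B\omega(B)e_1(B)\le\Delta^2,\qquad \sum_B\omega(B)e_2(B)\le\Delta,\qquad \sum_B\omega(B)e_3(B)\le\frac{\Delta^2}{10}.$$
The total weight of all branches is $60|W|$. By (3), the expected weight of the branches that are not clean is at most $30|W|+(\frac52+1+\frac18)\Delta$. This proves Claim 2.

The two claims give $22|W|\le10\Delta$, so $|W|\le\Delta/2$. ∎

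**Corollary 10.** $|X|\le158\,n/\Delta$.

*Proof.* Sum $1/d(x)$ over all triples $(x,y,w)$ with $x\in X$, $y\in N(x)$, $w\in N(y)$ and $L_{d(x)}(w)\le63$. By Proposition 9, the sum is at least $0.4\Delta|X|$.

For a fixed $w$ occurring in some triple, let $k$ be the least value of $d(x)$ among its triples. These triples contribute at most $L_k(w)\le63$. So $0.4\Delta|X|\le63n$. ∎

## 6. Proof of Theorem 1

Every vertex outside $X$ has degree greater than $\Delta/10$. By Corollaries 6 and 10,
$$\sum_v s(v)\le\Delta|X|+\frac{10}{\Delta}\sum_{v\notin X}d(v)s(v)\le158n+8010n<10^4n.$$
Hence $\bar d(G)=\Delta-\frac1n\sum_v s(v)>\Delta-10^4$. ∎

## References

1. Y. Cao and G. Chen, On the average degree of edge chromatic critical graphs, *J. Combin. Theory Ser. B* 147 (2021).
2. Y. Cao and G. Chen, On the average degree of edge chromatic critical graphs II, *J. Combin. Theory Ser. B* 145 (2020).
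3. Y. Cao, G. Chen, G. Jing and S. Shan, Independence number of edge-chromatic critical graphs, arXiv:1805.05996.
4. G. Chen, F. Folz and S. Shan, A sharp form of the Overfull Conjecture, arXiv:2611.32763.
5. G. Chen, Y. Ma, Y. Su and S. Wang, Average degrees of edge-$\Delta$-critical multigraphs, arXiv:2606.12271.
6. J. Feng, Y. Gao and J. Wu, The edge colorings of $K_5$-minor free graphs, arXiv:2002.10109.
7. R. Luo, L. Miao and Y. Zhao, The size of edge chromatic critical graphs with maximum degree 6, *J. Graph Theory* 60 (2009).
8. D. P. Sanders and Y. Zhao, On the size of edge chromatic critical graphs, *J. Combin. Theory Ser. B* 86 (2002).
9. M. Stiebitz, D. Scheide, B. Toft and L. M. Favrholdt, *Graph Edge Coloring: Vizing's Theorem and Goldberg's Conjecture*, Wiley, 2012.
10. V. G. Vizing, Critical graphs with given chromatic class, *Diskret. Analiz* 5 (1965).
11. V. G. Vizing, Some unsolved problems in graph theory, *Uspekhi Mat. Nauk* 23 (1968).
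12. D. R. Woodall, The average degree of an edge-chromatic critical graph II, *J. Graph Theory* 56 (2007).
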